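\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}
\newtheorem{facts}[thm]{Facts}
\numberwithin{equation}{section}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\be}{\begin{enumerate}[(1)]}
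\newcommand{\ee}{\end{enumerate}}

\begin{document}
\title{Hyperfinite subfactors with the simplest standard invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Jones and Penneys showed that the standard invariant of a proper II$_1$-subfactor contains the rectangular GICAR category, and asked how small the invariant can be at infinite index. We show that their lower bound is attained: there is a hyperfinite subfactor for which $A_0'\cap A_{2n}$ is the GICAR algebra of dimension $\binom{2n}{n}$ for all $n$. The generic subalgebra of the hyperfinite II$_1$-factor is such a subfactor, and there are examples in all McDuff factors and in all free products of II$_1$-factors.

Applying a similar method to a recent construction of Wan and Wu, we also obtain hyperfinite subfactors with Temperley-Lieb standard invariant at every real index $\lambda\geq 17$.
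\end{abstract}

\section{Introduction}

\subsection{Lower bounds for the standard invariant}

Let $A\subset B$ be a II$_1$-subfactor with Jones tower $A_0=A\subset A_1=B\subset A_2\subset\cdots$. When the index is finite, the centralizer algebras $A_0'\cap A_n$ contain the Temperley-Lieb algebras \cite{Jones}. This bound is sharp: at each index above $4$, Popa \cite{Popa} constructed a subfactor with no further structure.

At infinite index only the odd Jones projections survive, and the invariant is best described by bimodules \cite{Burns,Penneys}. Put $H=L^2(B)$ and $K=H\ominus L^2(A)$. Write $H^n$ and $K^n$ for the relative tensor powers over $A$, with $H^0=K^0=L^2(A)$. The standard invariant consists of the algebras $\cQ_n=\End_{A-A}(H^n)\cong A_0'\cap A_{2n}$ and the spaces $\cP_n\subset H^n$ of $A$-central vectors.

Jones and Penneys \cite{JP} found a structure which is always present. If $A\neq B$, the inclusion $L^2(A)\to H$ and its adjoint generate a faithful representation of the rectangular GICAR category $\mathsf{RG}$, whose morphisms are spanned by planar rook diagrams, as bimodule maps among the $H^n$. In particular, $\cQ_n$ contains the GICAR algebra
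$$
G_n=\bigoplus_{j=0}^n M_{\binom nj}(\C),\qquad \dim G_n=\binom{2n}{n}.
$$
They left the following problem open.

\begin{quest}[{\cite[Question 1.1 and Section 6.1]{JP}}]
How small can the standard invariant of an infinite index subfactor be? Can the bimodules $K^n$ be irreducible and pairwise inequivalent?
\end{quest}

They gave a bimodule whose centralizer algebras are the $G_n$, but it is not of the form $L^2(B)$. The smallest earlier subfactor example that we know is $R\rtimes\Stab(1)\subset R\rtimes S_\infty$ \cite{Penneys}, where $\dim\cQ_n$ is finite but grows superfactorially.

\subsection{The simplest standard invariant at infinite index}

We call a II$_1$-subfactor a \underline{GICAR subfactor} if the $K^n$, $n\geq0$, are non-zero, irreducible and pairwise inequivalent. Our main theorem answers the question above.

\begin{thm}\label{thm:A}
There is a hyperfinite GICAR subfactor. Its index is infinite, the representation of $\mathsf{RG}$ is full as well as faithful, and for all $n\geq 0$ we have $\dim\cP_n=1$ and
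$$
A_0'\cap A_{2n}\cong A_0'\cap A_{2n+1}\cong A_1'\cap A_{2n+2}\cong A_1'\cap A_{2n+3}\cong G_n .
$$
\end{thm}

This behavior is typical. Let $R$ be the hyperfinite II$_1$-factor, and let $\Sub(R)$ be the Polish space of its von Neumann subalgebras with the Effros-Mar\'echal topology.

\begin{thm}\label{thm:B}
The GICAR subfactors form a dense $G_\delta$ subset of $\Sub(R)$.
\end{thm}

\subsection{Examples in other factors}

The hyperfinite example can be carried into many other factors.

\begin{thm}\label{thm:C}
A {\rm II}$_1$-factor $B$ contains a GICAR subfactor $A$ in each of the following cases.
\be
\item $B$ is McDuff. Here we can take $A\cong B$.
\item $B=R*Q$ for a tracial von Neumann algebra $Q$.
\item $B=L(\F_t)$ with $1<t\leq\infty$. Here we can take $A\cong L(\F_\infty)$.
\item $B$ is a free product of two {\rm II}$_1$-factors.
\ee
\end{thm}

\subsection{Finite index}

The finite index counterpart of Theorem \ref{thm:A}, also recalled in \cite{JP}, asks for the indices of hyperfinite subfactors with Temperley-Lieb standard invariant. There are examples at various small indices (see Bisch and C\'aceres \cite{BC}), and Kitamura \cite{Kitamura} obtained all integers $\geq4$. Wan and Wu \cite{WW} recently constructed irreducible hyperfinite subfactors at all real indices $\geq 16$. We modify their subfactors so as to control the whole standard invariant.

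\begin{thm}\label{thm:D}
For every real $\lambda\geq17$, there is a hyperfinite subfactor of index $\lambda$ with Temperley-Lieb standard invariant.
\end{thm}

So at every index in $[17,\infty]$, the smallest possible standard invariant occurs inside $R$. Theorem \ref{thm:D} relies on the construction in the preprint \cite{WW}, in the form stated in Theorem \ref{thm:WW}. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} do not.

\subsection{Outline}

Section \ref{sec:criterion} gives a criterion for a GICAR subfactor. In Section \ref{sec:twists}, we construct commuting squares which push the standard invariant towards Temperley-Lieb at index $d^2$. In Section \ref{sec:hyperfinite}, we stack these squares with $d\to\infty$, so that the even Jones projections disappear, and we prove Theorems \ref{thm:A} and \ref{thm:B}. Sections \ref{sec:free} and \ref{sec:finite} prove Theorems \ref{thm:C} and \ref{thm:D}.

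Several ingredients have earlier sources. Kitamura \cite{Kitamura} builds Temperley-Lieb subfactors as inductive limits from finite dimensional representations of quantum groups, using the generation theorems of \cite{BCF,Chirvasitu}. Our twists are of this kind, and Lemma \ref{lem:fixed} is the easy stable range of Chirvasitu's theorem that $U_d$ and $\widehat{\F_d}$ topologically generate $U_d^+$. Direct sums of commuting squares are used to intersect standard invariants in \cite{Nicoara}. The gap estimate in Lemma \ref{lem:gap} is familiar from spin chains \cite{FNW}. Proposition \ref{prop:Jordan} is modeled on Jordan's theorem about permutation groups containing a large symmetric subgroup.

\subsection{Future research}

We have not decided whether every separable II$_1$-factor contains a GICAR subfactor; property (T) factors would be a good test. We also say nothing new about indices in $(4,17)$, and we do not expect $17$ to be optimal.

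\section{Bimodules and GICAR subfactors}\label{sec:criterion}

We collect some facts about the bimodules $H^n$ and reduce the GICAR property to a single condition.

\subsection{Relative tensor powers}

\begin{nota}
Inclusions of tracial von Neumann algebras are unital and trace preserving. We define $H,K,\cQ_n$ as above for any such inclusion $A\subset B$, and we write $E=E_A$ for the conditional expectation. We write $\M_d=M_d(\C)$, with normalized trace $\tr$.
\end{nota}

The tensors $x_1\otimes\cdots\otimes x_n$ with $x_i\in B$ are total in $H^n$, and those with all $E(x_i)=0$ are total in $K^n$. We have
\begin{equation}\label{eq:inner}
\langle x_1\otimes\cdots\otimes x_n,\,y_1\otimes\cdots\otimes y_n\rangle
=\tau\big(y_n^*E(\cdots E(y_1^*x_1)\cdots)x_n\big).
\end{equation}
For $z\geq0$ we have $x^*zx\leq\|z\|x^*x$ and $\tau(x^*E(z)x)\leq\|x\|^2\tau(z)$. Hence, for each $i$,
\begin{equation}\label{eq:bound}
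\|x_1\otimes\cdots\otimes x_n\|\leq\|x_i\|_2\prod_{j\neq i}\|x_j\|.
\end{equation}

\begin{facts}\label{facts}
\mbox{}
\be
\item Suppose $C\subset D$ forms a commuting square with $A\subset B$, i.e., $C\subset A$, $D\subset B$ and $E_A|_D=E_C$. By \eqref{eq:inner}, the bimodule $H^n$ of $C\subset D$ embeds isometrically in that of $A\subset B$, and likewise for $K^n$. Compression takes $A-A$ bimodule maps to $C-C$ bimodule maps.
\item Let $P$ be a finite factor. The $n$-th bimodule of $P\otimes A\subset P\otimes B$ is $L^2(P)\otimes H^n$, via
$$
(p_1\otimes x_1)\otimes\cdots\otimes(p_n\otimes x_n)\mapsto p_1\cdots p_n\otimes(x_1\otimes\cdots\otimes x_n).
$$
Its endomorphism algebra is $1\otimes\cQ_n$.
\item Expanding $H=L^2(A)\oplus K$ gives $H^n\cong\bigoplus_j\binom nj K^j$.
\ee
\end{facts}

\subsection{A criterion}

\begin{lem}\label{lem:criterion}
Let $A$ be a proper von Neumann subalgebra of a {\rm II}$_1$-factor $B$. Then $A\subset B$ is a GICAR subfactor if and only if, for each $n\geq1$, every $T\in\cQ_n$ acts on $K^n\subset H^n$ as a scalar.
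\end{lem}
\begin{proof}
Necessity follows from Facts \ref{facts}(3). Conversely, let $z$ be a central projection of $A$. Left multiplication by $z$ lies in $\cQ_1$, so after replacing $z$ by $1-z$ if necessary, $zK=0$. Then $zB\subset A$, so $zB(1-z)=0$ and $z\in\{0,1\}$. Thus $A$ is a factor, and $K^n\neq0$ for all $n$.

An endomorphism of $K^n$ extends by zero to $H^n$, so $K^n$ is irreducible. In particular $A$ is infinite dimensional, since otherwise $K$ and $B$ would be finite dimensional. Finally, an isomorphism $K^n\cong K^j$ with $j<n$ would give an element of $\cQ_n$ moving $K^n$ to an orthogonal summand.
\end{proof}

\begin{prop}\label{prop:invariant}
Every GICAR subfactor has all the properties listed in Theorem \ref{thm:A}.
\end{prop}
\begin{proof}
The bimodule $K$ is self-conjugate, so at finite index $K^2$ would contain $K^0$. Thus the index is infinite.

By Facts \ref{facts}(3), the bimodule maps $H^m\to H^n$ are spanned by the canonical partial isometries between copies of the same $K^j$. These are tensor products of the inclusion $L^2(A)\to H$, its adjoint, and the projection onto $K$, so they come from $\mathsf{RG}$. This proves fullness and $\cQ_n\cong G_n$. A non-zero central vector generates a copy of $K^0$, which has multiplicity one in $H^n$. Hence $\dim\cP_n=1$.

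By the multistep basic construction (see \cite[Section 5.2]{JP}), the other three algebras are $\End_{A-B}(H^{n+1})$, $\End_{B-A}(H^{n+1})$ and $\End_{B-B}(H^{n+2})$. It suffices to see that each of the families $K^j\otimes_AH$, $H\otimes_AK^j$ and $H\otimes_AK^j\otimes_AH$ consists of inequivalent irreducible bimodules. As $A-A$ bimodules, these are $K^j\oplus K^{j+1}$ in the first two cases and $K^j\oplus2K^{j+1}\oplus K^{j+2}$ in the third. So different $j$ give inequivalent bimodules. The summand $K^j$ has multiplicity one and is cyclic for the relevant actions of $B$, so every endomorphism is scalar.
\end{proof}

\section{Twists of matrix algebras}\label{sec:twists}

In this section $d\geq4$ is fixed and $V=L^2(\M_d)$. We construct the commuting squares used in Section \ref{sec:hyperfinite}.

\subsection{Temperley-Lieb operators for large $d$}

Identify $V$ with $\C^d\otimes\C^d$ by $e_{ij}\mapsto d^{-1/2}\epsilon_i\otimes\epsilon_j$. For $1\leq s<2n$, let $p_s\in B(V^{\otimes n})$ be the projection onto $\sum_i\epsilon_i\otimes\epsilon_i$ in legs $s,s+1$. The unital algebra $TL_{2n}$ generated by the $p_s$ is the span of the operators given by non-crossing pairings.

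The space $Z=\bigcap_s\ker p_s$ contains $\epsilon_1\otimes\epsilon_2\otimes\epsilon_1\otimes\cdots$. Each $S\in TL_{2n}$ acts on $Z$ as a scalar $\mu(S)$, and $|\mu(S)|\leq\|S\|$.

\begin{lem}\label{lem:gap}
Let $P$ be a matrix algebra, and let $x_1,\dots,x_n\in P\otimes\M_d$ be contractions with $E_P(x_i)=0$. Let $\xi=x_1\otimes\cdots\otimes x_n\in L^2(P)\otimes V^{\otimes n}$. Then for all $S\in TL_{2n}$,
$$
\|(1\otimes S)\xi-\mu(S)\xi\|\leq\frac{2\sqrt{2n}}{d}\,\|S\|.
$$
\end{lem}
\begin{proof}
Put $h=\sum_sp_s$. Any two projections satisfy $pq+qp\geq-\|pq\|(p+q)$. Non-adjacent $p_s$ commute and $\|p_sp_{s+1}\|=1/d$, so $h^2\geq(1-2/d)h\geq h/2$. Thus $h\geq\frac12$ on $Z^\perp$.

The projection $p_{2i-1}$ applies $E_P$ to $x_i$, so it kills $\xi$. We have $p_{2i}=d^{-2}m^*m$, where $m$ multiplies the $i$-th and $(i+1)$-st factors. By \eqref{eq:bound},
$$
\|(1\otimes p_{2i})\xi\|=d^{-1}\|x_1\otimes\cdots\otimes x_ix_{i+1}\otimes\cdots\otimes x_n\|\leq d^{-1}.
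$$
So the squared distance from $\xi$ to $L^2(P)\otimes Z$ is at most $2\langle(1\otimes h)\xi,\xi\rangle\leq2n/d^2$. The operator $S-\mu(S)$ kills $Z$ and has norm at most $2\|S\|$.
\end{proof}

\subsection{Twists and their fixed points}

\begin{defn}
A \underline{twist} of $\M_d$ is a unital $*$-homomorphism $\iota:\M_d\to\M_r\otimes\M_d$ with $(\id\otimes\tr)\iota(x)=\tr(x)1$. By Facts \ref{facts}, it induces an isometry $J_\iota:V^{\otimes n}\to L^2(\M_r)\otimes V^{\otimes n}$. We put $\Phi_\iota(S)=J_\iota^*(1\otimes S)J_\iota$ for $S\in B(V^{\otimes n})$.
\end{defn}

\begin{lem}\label{lem:semigroup}
The maps $\Phi_\iota$ contract both the operator norm and the Hilbert-Schmidt norm. They are closed under composition and under finite averages, simultaneously for all $n$.
\end{lem}
\begin{proof}
Take an orthonormal basis $(v_\alpha)$ of $V$ and write $\iota(v_\beta)=\sum_\alpha U_{\alpha\beta}\otimes v_\alpha$. Then
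$$
\sum_\alpha U_{\alpha\beta}^*U_{\alpha\gamma}=(\id\otimes\tr)\iota(v_\beta^*v_\gamma)=\delta_{\beta\gamma}.
$$
By finite dimensionality, $U=(U_{\alpha\beta})\in\M_r\otimes B(V)$ is unitary. With $U^{(n)}=U_{01}\cdots U_{0n}$ in leg notation, $J_\iota\xi=U^{(n)}(\widehat1\otimes\xi)$. Hence $\Phi_\iota(S)=(\tr\otimes\id)(U^{(n)*}(1\otimes S)U^{(n)})$, which gives the first assertion.

The twist $(\id\otimes\iota_2)\iota_1$ gives $\Phi_{\iota_1}\Phi_{\iota_2}$. Given finitely many twists, we repeat each one block diagonally so that all have the same $r$. Their block diagonal sum then gives the average.
\end{proof}

\begin{lem}\label{lem:fixed}
If $2n\leq d$ and $S\in B(V^{\otimes n})$ is fixed by every $\Phi_\iota$, then $S\in TL_{2n}$.
\end{lem}
\begin{proof}
Consider the coefficients $\langle S(e_{i_1j_1}\otimes\cdots\otimes e_{i_nj_n}),e_{k_1l_1}\otimes\cdots\otimes e_{k_nl_n}\rangle$ as a function $S(a)$ of
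$$
a=(a_1,\dots,a_{4n})=(l_n,k_n,\dots,l_1,k_1,i_1,j_1,\dots,i_n,j_n).
$$
Inner automorphisms are twists with $r=1$. So by Schur-Weyl duality, $S(a)=\sum_\pi c_\pi\delta_\pi(a)$. Here $\pi$ runs over the pairings of odd with even positions, and $\delta_\pi(a)$ is $1$ if $a$ is constant on the pairs of $\pi$ and $0$ otherwise.

Given unitaries $g_1,\dots,g_d\in\M_r$, the map $e_{ij}\mapsto g_ig_j^*\otimes e_{ij}$ is a twist. The corresponding $\Phi_\iota$ multiplies $S(a)$ by the trace of
$$
w(a)=g_{a_1}g_{a_2}^{-1}\cdots g_{a_{4n-1}}g_{a_{4n}}^{-1}.
$$
Suppose $\pi$ has a crossing. Choose $a$ by giving the $2n$ pairs of $\pi$ distinct labels, so that $S(a)=c_\pi$. A free cancellation in $w(a)$ deletes a pair of $\pi$ whose points are adjacent. Thus $w(a)$ is a non-trivial word in $\F_d$. It has trace zero in the regular representation of some finite quotient of $\F_d$, so $c_\pi=0$.
\end{proof}

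\begin{prop}\label{prop:twist}
There is a twist $\iota$ of $\M_d$ such that, for all $n\leq d/2$ and all contractions $S\in B(V^{\otimes n})$, the operator $\Phi_\iota(S)$ is within $1/d$ of a contraction in $TL_{2n}$.
\end{prop}
\begin{proof}
Let the $\Phi_\iota$ act on the finite dimensional Hilbert space $\bigoplus_{n\leq d/2}B(V^{\otimes n})$. Finitely many of them already cut out the common fixed space. By strict convexity, their average $\Psi$ has exactly this fixed space. By the mean ergodic theorem, $\frac1k(\Psi+\dots+\Psi^k)$ converges in norm to the projection onto it. These means are of the form $\Phi_\iota$ by Lemma \ref{lem:semigroup}. Their limit contracts the operator norm and takes values in the $TL_{2n}$ by Lemma \ref{lem:fixed}.
\end{proof}

\section{Hyperfinite GICAR subfactors}\label{sec:hyperfinite}

\subsection{The construction}

The following theorem and Proposition \ref{prop:invariant} prove Theorem \ref{thm:A}. The extra assertions are needed for Theorems \ref{thm:B} and \ref{thm:C}.

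\begin{thm}\label{thm:construction}
Let $P$ be a matrix algebra and $d\geq1$. There is a hyperfinite GICAR subfactor $A\subset B$ which forms a commuting square with $P\subset P\otimes\M_d$. Moreover, there is a set of unitaries $1\in\cU\subset B$ such that $E(u^*v)=\delta_{u,v}$ for $u,v\in\cU$ and $L^2(B)=\bigoplus_{u\in\cU}uL^2(A)$.
\end{thm}
\begin{proof}
Put $d_k=2^{k+1}d$, and let $\iota_k:\M_{d_k}\to\M_{r_k}\otimes\M_{d_k}$ be a twist as in Proposition \ref{prop:twist}. Define
$$
A^{(1)}=P,\qquad A^{(k+1)}=A^{(k)}\otimes\M_{r_k},\qquad B^{(k)}=A^{(k)}\otimes\M_{d_k}.
$$
Embed $B^{(k)}$ in $B^{(k+1)}$ in two steps:
$$
A^{(k)}\otimes\M_{d_k}\xrightarrow{\ \id\otimes\iota_k\ }A^{(k+1)}\otimes\M_{d_k}\xrightarrow{\ x\mapsto x\otimes1\ }A^{(k+1)}\otimes\M_{d_k}\otimes\M_2 .
$$
Both steps are commuting squares. Let $A\subset B$ be the weak closure of the inductive limit. Then $B\cong R$, $A\neq B$, and all the finite stages form commuting squares with $A\subset B$. So does $P\subset P\otimes\M_d$, which sits in $B^{(1)}$.

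We verify Lemma \ref{lem:criterion}. Let $T\in\cQ_n$ be a contraction, and let $\Pi_k$ be the projection of $H^n$ onto the $n$-th bimodule of $A^{(k)}\subset B^{(k)}$. By \eqref{eq:bound}, $\Pi_k\to1$ strongly. By Facts \ref{facts}, the compression of $T$ to the intermediate stage $A^{(k+1)}\subset A^{(k+1)}\otimes\M_{d_k}$ is $1\otimes S_k$ for a contraction $S_k$. Hence
$$
\Pi_kT\Pi_k=1\otimes\Phi_{\iota_k}(S_k).
$$
Suppose $d_k\geq2n$. By Proposition \ref{prop:twist} and Lemma \ref{lem:gap}, there is a scalar $\mu_k$ with $|\mu_k|\leq1$ such that
$$
\|\Pi_kT\xi-\mu_k\xi\|\leq\frac{1+2\sqrt{2n}}{d_k}
$$
whenever $\xi=x_1\otimes\cdots\otimes x_n$ for contractions $x_i\in B^{(k)}$ with $E(x_i)=0$. Let $\mu$ be a limit point of $(\mu_k)$. Fixing $\xi$ and letting $k\to\infty$ gives $T\xi=\mu\xi$. Such $\xi$ are total in $K^n$, so $A\subset B$ is a GICAR subfactor.

For the last assertion, let $\cU_1$ be the clock and shift basis of $\M_{d_1}$. Given $\cU_k\subset B^{(k)}\subset A^{(k+1)}\otimes\M_{d_k}$, let $\cU_{k+1}$ consist of the $u\otimes\sigma$, where $u\in\cU_k$ and $\sigma\in\M_2$ is the identity or a Pauli matrix. By induction, $\cU_k$ consists of $d_k^2$ unitaries which are orthonormal over $A$. Counting dimensions gives $B^{(k)}=\bigoplus_{u\in\cU_k}uA^{(k)}$. Take $\cU=\bigcup_k\cU_k$.
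\end{proof}

\subsection{The generic subalgebra}

Recall that $\Sub(R)$ is Polish, and that $C_j\to C$ if and only if $\|E_{C_j}(x)-E_C(x)\|_2\to0$ for all $x\in R$ \cite{HW}. Monotone sequences converge. Theorem \ref{thm:B} follows from the next two lemmas.

\begin{lem}
The GICAR subfactors form a $G_\delta$ subset of $\Sub(R)$.
\end{lem}
\begin{proof}
For $C\in\Sub(R)$ and $x\in R^n$, consider the following vectors in the $n$-th bimodule of $C\subset R$:
$$
\eta_C(x)=x_1\otimes\cdots\otimes x_n,\qquad \xi_C(x)=(x_1-E_Cx_1)\otimes\cdots\otimes(x_n-E_Cx_n).
$$
For $x,y,x',y'\in R^n$, let $f(C)$ be the supremum, over contractive $C-C$ bimodule maps $T$, of
$$
\big|\langle T\xi_C(x),\eta_C(y)\rangle\langle\xi_C(x'),\eta_C(y')\rangle-\langle T\xi_C(x'),\eta_C(y')\rangle\langle\xi_C(x),\eta_C(y)\rangle\big|.
$$
Let the entries range over a countable $\|\cdot\|_2$-dense subset of the unit ball of $R$, and let $n$ vary. By Lemma \ref{lem:criterion}, $C$ is a GICAR subfactor exactly when $C\neq R$ and all these countably many functions vanish at $C$. So it suffices to show that $f$ is upper semicontinuous.

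Suppose $C_j\to C$, and let $T_j$ be contractive $C_j-C_j$ bimodule maps. By \eqref{eq:inner}, inner products among the $\eta_{C_j}(x)$ converge to those among the $\eta_C(x)$. So along any free ultrafilter $\omega$,
$$
\langle T\eta_C(x),\eta_C(y)\rangle=\lim_{j\to\omega}\langle T_j\eta_{C_j}(x),\eta_{C_j}(y)\rangle
$$
defines a contraction $T$. It is a $C-C$ bimodule map by \eqref{eq:bound}, because $E_{C_j}(c)\to c$ for $c\in C$. Again by \eqref{eq:bound}, the same limit formula holds with $\xi$ in place of the first $\eta$. Hence $\limsup_jf(C_j)\leq f(C)$.
\end{proof}

\begin{lem}
The GICAR subfactors are dense in $\Sub(R)$.
\end{lem}
\begin{proof}
Let $X$ be their closure. We use that all subalgebras of $R$ are hyperfinite \cite{Connes}.

Let $P\subset R$ be a matrix algebra. Choose increasing matrix algebras $D_j$ generating $P'\cap R$, and apply Theorem \ref{thm:construction} to $P\subset P\otimes D_j$. The resulting $B$ is isomorphic to $R$ by a map fixing $P\otimes D_j$. We obtain GICAR subfactors of $R$ whose expectations agree with $E_P$ on $P\otimes D_j$. Thus $P\in X$. Taking increasing limits, $X$ contains every subfactor.

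Next let $G\subset U(R)$ be a finite group, and let $\alpha$ be an outer action of $G$ on $R$. The action $\Ad g\otimes\alpha_g$ on $R\otimes R$ is outer. Its fixed point algebra $P$ is a factor, and $E_P(x\otimes1)=E_{G'\cap R}(x)\otimes1$. Choose isomorphisms $\theta_j:R\otimes R\to R$ with $\theta_j(x\otimes1)=x$ on the $j$-th term of a generating chain of matrix algebras. Then $\theta_j(P)\to G'\cap R$, so $G'\cap R\in X$.

A finite dimensional algebra is spanned by a finite group of unitaries. Taking decreasing limits, $X$ contains $C'\cap R$ for every $C\in\Sub(R)$. Every finite dimensional subalgebra is its own relative bicommutant, so it lies in $X$. Taking increasing limits gives $X=\Sub(R)$.
\end{proof}

\section{Tensor products and free products}\label{sec:free}

We now prove Theorem \ref{thm:C}. Fix a hyperfinite GICAR subfactor $C\subset D$ with a unitary basis $\cU$ as in Theorem \ref{thm:construction}. Denote its bimodules by $H_0^n$ and $K_0^n$.

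\begin{prop}\label{prop:free}
Let $Q$ be a tracial von Neumann algebra and $B=D*Q$. Let $A$ be generated by $C$ and the algebras $u^*Qu$ for $u\in\cU$. Then $A$ is the free product of these algebras, and $A\subset B$ is a GICAR subfactor.
\end{prop}
\begin{proof}
Consider a word
$$
c_0(u_1^*q_1u_1)c_1\cdots(u_k^*q_ku_k)c_k,\qquad k\geq1,
$$
where $u_i\in\cU$, $q_i\in Q$, $\tau(q_i)=0$ and $c_i\in C$, with $\tau(c_i)=0$ whenever $0<i<k$ and $u_i=u_{i+1}$. For $0<i<k$ we have $\tau(u_ic_iu_{i+1}^*)=\tau(c_iE_C(u_{i+1}^*u_i))=0$. So the word is killed by $E_D$. This proves freeness, and it shows that $C\subset D$ forms a commuting square with $A\subset B$. In particular $A\neq B$.

The space $\bigoplus_{u\in\cU}uL^2(A)$ is the closed span of $DA$, so it is invariant under left multiplication by $D$. It is also invariant under $Q$, since $qu=u(u^*qu)$. Hence it equals $L^2(B)$. Moving coefficients to the right in an elementary tensor, we find
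$$
H^n=H_0^n\otimes_CL^2(A),\qquad K^n=K_0^n\otimes_CL^2(A).
$$
By freeness, $L^2(A)\ominus L^2(C)$ is a multiple of the coarse $C-C$ bimodule. So the two actions of $C$ on $H^n\ominus H_0^n$ extend to a normal representation of the II$_1$-factor $C\,\overline\otimes\,C^{\rm op}$, which has no irreducible subrepresentation.

Now let $T\in\cQ_n$. As $K_0^n$ is irreducible, $T$ maps it into $H_0^n$. By Facts \ref{facts}(1) and Lemma \ref{lem:criterion}, $T$ is scalar on $K_0^n$. It commutes with the right action of $A$, so it is scalar on $K^n$. Since $B$ is a II$_1$-factor, Lemma \ref{lem:criterion} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
For (1), use $B\otimes C\subset B\otimes D\cong B$ and Facts \ref{facts}(2). Part (2) is Proposition \ref{prop:free}.

Amplification is an equivalence of tensor categories of bimodules, so it preserves the GICAR property. For (3), recall from \cite{Dykema,Radulescu} that $R*L(\F_k)\cong L(\F_{k+1})$ for $k=1,2,\dots,\infty$. Also, every $L(\F_t)$ with $t<\infty$ is an amplification of $L(\F_2)$, and all amplifications of $L(\F_\infty)$ are isomorphic. Now take $Q=L(\F_1)$ or $Q=L(\F_\infty)$; in both cases $A\cong R*L(\F_\infty)$.

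For (4), we have $(M*N)^{1/2}\cong M^{1/2}*N^{1/2}*L(\F_3)$ for II$_1$-factors $M$ and $N$ \cite{DR}. This has the form $R*Q$.
\end{proof}

\section{Temperley-Lieb subfactors}\label{sec:finite}

In this section we prove Theorem \ref{thm:D}. Fix a real $\lambda\geq17$ and put $L=\lfloor\lambda\rfloor-6$. Then
\begin{equation}\label{eq:L}
L\geq11\qquad\text{and}\qquad2L>\lambda+4 .
\end{equation}

\subsection{Leaves and magic unitaries}

\begin{defn}
A system of \underline{leaves} for an inclusion $C\subset D$ is a family of mutually orthogonal central projections $z_1,\dots,z_L\in D$ with $Dz_a=Cz_a$ and $E_C(z_a)=\lambda^{-1}1$. We put $z_0=1-\sum_{a=1}^Lz_a$.
\end{defn}

\begin{thm}[Wan and Wu \cite{WW}]\label{thm:WW}
There is an irreducible subfactor $C\subset D$ of index $\lambda$, generated by an increasing sequence of finite dimensional inclusions $C_k\subset D_k$, such that
\be
\item $\|E_C(x)-E_{C_k}(x)\|_2\leq\varepsilon_k\|x\|$ for $x\in D_k$, where $\varepsilon_k\to0$, and
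\item each $C_k\subset D_k$ has a system of leaves.
\ee
\end{thm}

This is the subfactor constructed for \cite[Theorem 1.1]{WW}. Property (1) comes from the summable errors in Proposition 2.1 there. For (2), their Lemma 3.2 gives at least $L$ leaves at each row vertex of the inclusion graph. Number $L$ of them at each vertex, and let $z_a$ be the sum of the units of the blocks numbered $a$, as in the proof of their Lemma 3.3.

A \underline{magic unitary} is an $L\times L$ matrix $u=(u_{ba})$ of projections in some $\M_r$ whose rows and columns sum to $1$. If $C\subset D$ has leaves, define $\iota_u:D\to\M_r\otimes D$ by
\begin{equation}\label{eq:magic}
\iota_u\Big(xz_0+\sum_ac_az_a\Big)=1\otimes xz_0+\sum_{a,b}u_{ba}\otimes c_az_b\qquad(x\in D,\ c_a\in C).
\end{equation}
This is a unital $*$-homomorphism with $\iota_u(c)=1\otimes c$ on $C$ and $(\id\otimes E_C)\iota_u(x)=1\otimes E_C(x)$ on $D$. So it gives a commuting square.

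Write $u^{(n)}$ for the matrix with entries $u_{b_1a_1}\cdots u_{b_na_n}$. Let $W_n\subset(\C^L)^{\otimes n}$ be the space of functions of $(a_1,\dots,a_n)$ which sum to zero in each variable and vanish when two adjacent variables agree.

\begin{lem}\label{lem:magic}
For each $n$ there is a magic unitary $u$, having the identity matrix as a direct summand, with the following property. Suppose $l\leq n$ and $S:(\C^L)^{\otimes n}\to(\C^L)^{\otimes l}$ satisfies $Su^{(n)}=u^{(l)}S$. Then $S$ kills $W_n$ if $l<n$, and $S$ acts on $W_n$ as a scalar if $l=n$.
\end{lem}
\begin{proof}
For the universal magic unitary, which defines $S_L^+$, the solutions $S$ are spanned by the non-crossing partitions with $n$ inputs and $l$ outputs \cite{BS}. The $*$-algebra generated by its entries has a separating family of finite dimensional $*$-representations \cite{BCF}. Since $S$ ranges over a finite dimensional space, a finite direct sum of these representations has the same solutions for all $l\leq n$. Add the identity matrix as a further summand.

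If $l\leq n$, a non-crossing partition other than the identity has an input which is a singleton, or has two adjacent inputs in one block. In both cases it kills $W_n$.
\end{proof}

\subsection{A criterion for irreducibility}

Let $A\subset B$ be an irreducible subfactor of index $\lambda$. We recall some standard facts \cite{PP,Penneys}. The multiplication $m:H^2\to H$ satisfies $mm^*=\lambda$. The Jones-Wenzl projection $F_n\in\cQ_n$ projects onto the common kernel of the maps which apply $E$ to one factor or multiply two adjacent factors. Given a left basis $\{\alpha\}$ and a right basis $\{\beta\}$ for $B$ over $A$, the formulas
$$
\langle\Tr_\ell(T)\xi,\xi\rangle=\sum_\alpha\langle T(\alpha\otimes\xi),\alpha\otimes\xi\rangle,\qquad
\langle\Tr_r(T)\xi,\xi\rangle=\sum_\beta\langle T(\xi\otimes\beta),\xi\otimes\beta\rangle
$$
define faithful positive maps $\cQ_n\to\cQ_{n-1}$, independent of the bases. Both send $F_n$ to $\kappa_nF_{n-1}$, where $\kappa_1=\lambda-1$ and $\kappa_{n+1}=\lambda-2-\kappa_n^{-1}>0$.

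Suppose $z_1,\dots,z_L\in B$ are orthogonal projections with $E(z_a)=\lambda^{-1}1$, and put $v_a=\lambda^{1/2}z_a$. Then $E(v_av_b)=\delta_{ab}$. Sending the standard basis of $\C^L$ to the $v_a$, we regard $(\C^L)^{\otimes n}$ as a subspace of $H^n$. Then $W_n\subset F_nH^n$, and any orthonormal subset of $\C^L$ extends to a left basis and to a right basis. Since $m(v_a\otimes v_a)=\lambda^{1/2}v_a$, equality in the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:diag}
m^*v_a=\lambda^{1/2}\,v_a\otimes v_a .
\end{equation}

\begin{prop}\label{prop:Jordan}
Let $n\geq1$, and suppose $F_{n-1}$ is minimal in $\cQ_{n-1}$. If a projection $p\leq F_n$ in $\cQ_n$ kills $W_n$, then $p=0$.
\end{prop}
\begin{proof}
Suppose $p\neq0$, and put $o=L^{-1/2}\sum_av_a$. We contradict \eqref{eq:L}.

\smallskip\noindent\underline{$n=1$:}
For $T\in\cQ_1$, the $A-B$ bimodule map $m(T\otimes1)m^*$ is a scalar by irreducibility. Evaluating it at $1$, where $m^*1=\sum_\beta\beta\otimes\beta^*$, and at $v_a$, we get $\Tr_r(T)=\lambda\langle Tv_a,v_a\rangle$. Symmetrically, $\Tr_\ell(T)$ has the same value. The product of the two dimensions of the bimodule $pH$ is at least $1$, so $\Tr_r(p)\geq1$.

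Let $q$ be the sum of $p$ and the projection onto $L^2(A)$. Then $\Tr_r(q)\geq2$. As $q$ kills $W_1$, the vector $qv_a$ does not depend on $a$. Therefore $1\geq\|qo\|^2=L\|qv_1\|^2\geq2L/\lambda$, a contradiction.

\smallskip
Now let $n\geq2$. By minimality, $\Tr_r(p)$ and $\Tr_\ell(p)$ are positive multiples of $F_{n-1}$. Fix a unit vector $\eta\in W_{n-2}$, omitted when $n=2$, and consider the array
$$
t_{\alpha\beta}=\|p(\alpha\otimes\eta\otimes\beta)\|^2\geq0.
$$
Summing it in both orders shows that the two multiples are equal, say to $\gamma>0$, and that
\begin{equation}\label{eq:array}
\sum_\beta t_{\alpha\beta}=\gamma\|F_{n-1}(\alpha\otimes\eta)\|^2,\quad
\sum_\alpha t_{\alpha\beta}=\gamma\|F_{n-1}(\eta\otimes\beta)\|^2,\quad
\sum_{\alpha,\beta}t_{\alpha\beta}=\gamma\kappa_{n-1}.
\end{equation}

\smallskip\noindent\underline{$n\geq3$:}
Let $\eta$ be the tensor whose factors alternate between $(v_1-v_2)/\sqrt2$ and $(v_3-v_4)/\sqrt2$. Let $X\subset W_1$ consist of the functions vanishing on the support of the first factor of $\eta$. Define $Y$ in the same way from the last factor. Both have dimension $L-3$, and $X\otimes\eta\otimes Y\subset W_n$.

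Choose $\{\alpha\}$ and $\{\beta\}$ to contain orthonormal bases of $X$ and $Y$ respectively. The corresponding $L-3$ rows and $L-3$ columns each sum to $\gamma$, and the array vanishes where they meet. Hence $2(L-3)\leq\kappa_{n-1}<\lambda-2$, a contradiction.

\smallskip\noindent\underline{$n=2$:}
Choose both bases to contain $o$ and an orthonormal basis $\{f\}$ of $W_1$. Let $\sigma$ be the sum of the array over the block indexed by $\{f\}\times\{f\}$. By \eqref{eq:array},
\begin{equation}\label{eq:two}
2(L-1)\gamma-\sigma\leq(\lambda-1)\gamma .
\end{equation}
Define $\Delta v_a=v_a\otimes v_a$. By \eqref{eq:diag}, $p$ kills $\Delta(\C^L)$. The complement of $W_2$ in $W_1\otimes W_1$ is the orthogonal projection of $\Delta(\C^L)$ to $W_1\otimes W_1$. It has the orthogonal basis
$$
\Delta f-L^{-1/2}(o\otimes f+f\otimes o),\qquad\Delta o-L^{-1/2}\,o\otimes o,
$$
with squared norms $1-2/L$ and $1-1/L$ respectively. Now $\sigma$ is the trace of the form $\|p(\cdot)\|^2$ on $W_1\otimes W_1$, and $p$ kills $W_2$. Therefore
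$$
\sigma=\frac1{L-2}\sum_f\|p(o\otimes f+f\otimes o)\|^2+\frac{\|p(o\otimes o)\|^2}{L-1}\leq\frac{4\gamma}{L-2}+\frac{\gamma}{L-1}<\gamma,
$$
since the row and the column of $o$ each sum to at most $\gamma$. Then \eqref{eq:two} gives $2L<\lambda+2$, a contradiction.
\end{proof}

\subsection{The construction}

Let $C_k\subset D_k$ be as in Theorem \ref{thm:WW}. Choose a sequence of magic unitaries $u_j$ over $\M_{r_j}$ in which, for each $n$, a fixed magic unitary from Lemma \ref{lem:magic} occurs infinitely often. Put $P_1=\C$ and $P_{j+1}=\M_{r_j}\otimes P_j$. For integers $k_1<k_2<\cdots$, define
\begin{align*}
A^{(j)}&=P_j\otimes C_{k_j},& A^{(j)}_+&=P_{j+1}\otimes C_{k_j},\\
B^{(j)}&=P_j\otimes D_{k_j},& B^{(j)}_+&=P_{j+1}\otimes D_{k_j}.
\end{align*}
The inclusion $A^{(j)}\subset B^{(j)}$ has leaves. Embed $B^{(j)}$ in $B^{(j)}_+$ by $\iota_{u_j}$, and embed $B^{(j)}_+$ in $B^{(j+1)}$ in the obvious way. We choose the $k_j$ recursively, so large that:
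\begin{enumerate}[(a)]
\item $\|E_{P_{j+1}\otimes C}(x)-E_{A^{(j)}_+}(x)\|_2\leq2^{-j}\|x\|$ for $x\in B^{(j)}_+\subset P_{j+1}\otimes D$;
\item for $j\geq2$ and $x\in B^{(j-1)}_+$, the average of $gxg^*$ over $g\in U(A^{(j)})$ is within $\|x\|/j$ of $\tau(x)$ in $\|\cdot\|_2$.
\end{enumerate}
Condition (a) can be met by Theorem \ref{thm:WW}(1), because $P_{j+1}$ does not depend on the $k_i$. Condition (b) can be met because $P_j\otimes C\subset P_j\otimes D$ is irreducible and $B^{(j-1)}_+$ is finite dimensional. Let $A\subset B$ be the weak closure of the inductive limit.

\begin{lem}
$A\subset B$ is an irreducible hyperfinite subfactor of index $\lambda$.
\end{lem}
\begin{proof}
If $y\in A'\cap B$, then (b) gives $\tau(xy)=\tau(x)\tau(y)$ for $x\in\bigcup_jB^{(j)}$. So $y$ is a scalar, and both algebras are hyperfinite II$_1$-factors.

The embeddings $\iota_{u_j}$ are commuting squares. Summing the errors in (a), we get
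\begin{equation}\label{eq:approx}
\|E_A(x)-E_{A^{(j)}_+}(x)\|_2\leq2^{1-j}\|x\|\qquad(x\in B^{(j)}_+).
\end{equation}
We compute the index as in \cite[Proposition 2.1]{WW}, using the Pimsner-Popa formula $[B:A]^{-1}=\max\{c\mid E_A(x)\geq cx\text{ for all }x\geq0\}$ \cite{PP}. For positive $x\in B^{(j)}_+$, form $y_j=E_{B^{(j)}_+}E_{P_{j+1}\otimes C}(x)$ inside $P_{j+1}\otimes D$. Then $y_j\geq\lambda^{-1}x$. For fixed $x$, (a) and \eqref{eq:approx} show that $y_j\to E_A(x)$. Thus $[B:A]\leq\lambda$. Conversely, a leaf $z\in B^{(j)}$ has trace $\lambda^{-1}$, and $\tau(zE_A(z))\to\lambda^{-2}$ as $j\to\infty$. Thus $[B:A]\geq\lambda$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:D}]
We show by induction that each $F_n$ is minimal in $\cQ_n$. This is clear for $n=0$. Fix $n\geq1$, and let $u$ be the chosen magic unitary for $n$, with entries in $\M_r$. Let $\omega$ be a free ultrafilter concentrated on $\{j\mid u_j=u\}$.

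The ultrapower $A^\omega\subset B^\omega$ has the same standard invariant as $A\subset B$, and a basis for $B$ over $A$ is also a basis for $B^\omega$ over $A^\omega$ \cite{PP}. Put $\cA=\prod_\omega A^{(j)}$ and $\cB=\prod_\omega B^{(j)}$. This inclusion has leaves $z_1,\dots,z_L$. The ultraproduct of the $A^{(j)}_+\subset B^{(j)}_+$ is $\M_r\otimes\cA\subset\M_r\otimes\cB$. By \eqref{eq:approx}, we have a chain of commuting squares
$$
\begin{array}{ccccccc}
B&\subset&\cB&\xrightarrow{\ \iota_u\ }&\M_r\otimes\cB&\subset&B^\omega\\
\cup&&\cup&&\cup&&\cup\\
A&\subset&\cA&\subset&\M_r\otimes\cA&\subset&A^\omega .
\end{array}
$$
A basis for the first column is therefore a basis for every column. So the $n$-th bimodule of each column is generated, as a right module, by that of the first, and it is invariant under $\cQ_n$.

Let $\cH=L^2(\cB)$, with tensor powers $\cH^n$ over $\cA$. An element $T\in\cQ_n$ acts on $\cH^n$ by some $T_1$. By Facts \ref{facts}(2), it acts on $L^2(\M_r)\otimes\cH^n$ by some $1\otimes T_2$. The isometry $J$ induced by $\iota_u$ satisfies $(1\otimes T_2)J=JT_1$. Let $e\in\M_r$ be the support of the identity summand of $u$. Then $eJ\xi=\widehat e\otimes\xi$, so $T_1=T_2$. Thus
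\begin{equation}\label{eq:intertwine}
(1\otimes T_1)J=JT_1.
\end{equation}

As an $\cA-\cA$ bimodule, $\cH=(L^2(\cA)\otimes\C^L)\oplus\cH_0$, where $\cH_0=L^2(\cB z_0)$. So $\cH^n$ is a direct sum of spaces $\cH_0^{n-l}\otimes(\C^L)^{\otimes l}$, and by \eqref{eq:magic}, $J$ acts on each of these by $u^{(l)}$. Consider the block of $T_1$ from $L^2(\cA)\otimes(\C^L)^{\otimes n}$ to one such summand. Pairing it with vectors in $L^2(\cA)$ and $\cH_0^{n-l}$ gives a scalar matrix $S$, and \eqref{eq:intertwine} says that $Su^{(n)}=u^{(l)}S$.

By Lemma \ref{lem:magic}, $T_1$ preserves $L^2(\cA)\otimes W_n$ and acts there as $\chi(T)\otimes1$. The operator $\chi(T)$ is an $\cA-\cA$ bimodule map of $L^2(\cA)$. So $\chi$ is a $*$-homomorphism from $\cQ_n$ to the center of $\cA$.

Suppose $F_n$ is a sum of two non-zero projections. One of them, say $p$, has $q=1-\chi(p)\neq0$. The projection $q$ commutes with the $z_a$, and $p$ kills $qW_n$. The corner $qA^\omega q\subset qB^\omega q$ has the same standard invariant as $A\subset B$. Applying Proposition \ref{prop:Jordan} to this corner and the projections $qz_a$ gives $p=0$, a contradiction.

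Hence all the bimodules $F_nH^n$ are irreducible. Their dimensions $\kappa_1\cdots\kappa_n$ are distinct, so they are pairwise inequivalent. The Temperley-Lieb algebra decomposes $H^n$ into copies of the $F_jH^j$ with $j\leq n$, so it is all of $\cQ_n$. The principal graph is therefore $A_\infty$, and the standard invariant is Temperley-Lieb.
\end{proof}

\end{document}
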